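\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Gehring--Hayman inequality is not dimension-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heinonen--Rohde and V\"ais\"al\"a asked whether the Gehring--Hayman inequality holds for freely quasiconformal images of uniform domains in Banach spaces. We show that the answer is negative in every infinite-dimensional Banach space, contrary to a recently announced result. The counterexample is bi-Lipschitz equivalent to the unit ball in the quasihyperbolic metric. It is a linearly locally connected, Gromov hyperbolic John domain, and it is not inner uniform.

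We also determine the order of growth in finite dimensions: the optimal Gehring--Hayman and ball separation constants of $\delta$-hyperbolic domains in $\R^n$ are exponential in $n$ for each fixed large $\delta$. The upper bound holds in $Q$-doubling length spaces, in the form $Q^{C\delta}$. Finally, in arbitrary length spaces, we prove that the cone condition for nearly shortest quasihyperbolic curves characterizes Gromov hyperbolic John domains, whereas the cone condition for geodesics does not.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the role of dimension in the theory of John, uniform and Gromov hyperbolic domains. We begin with the definitions. Let $\Omega$ be a proper subdomain of a length space $(X,d)$. Write $d_\Omega(z)=\dist(z,\partial\Omega)$, and let $\sigma(x,y)$ be the infimum of the lengths $\ell(\alpha)$ of curves $\alpha\subset\Omega$ from $x$ to $y$.

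\begin{defn}
A rectifiable curve $\gamma\subset\Omega$ from $x$ to $y$ is a \emph{double $a$-cone curve}, $a\ge1$, if
\[
\min\{\ell(\gamma[x,z]),\ell(\gamma[z,y])\}\le a\,d_\Omega(z)\qquad\text{for all }z\in\gamma.
\]
The domain is \emph{$a$-John} if any two of its points are joined by such a curve. It is \emph{$a$-inner uniform} if the curve can be chosen with $\ell(\gamma)\le a\,\sigma(x,y)$, and \emph{$a$-uniform} if it can be chosen with $\ell(\gamma)\le a\,d(x,y)$.
\end{defn}

The natural candidates for these curves come from the quasihyperbolic metric. Put $\ell_k(\gamma)=\int_\gamma ds/d_\Omega$, and let $k(x,y)$ be the infimum of $\ell_k(\gamma)$ over curves in $\Omega$ from $x$ to $y$.

\begin{defn}
A curve $\gamma$ from $x$ to $y$ is a \emph{$\lambda$-quasigeodesic} if $\ell_k(\gamma[u,v])\le\lambda k(u,v)$ for all its subcurves. It is a \emph{geodesic} if this holds with $\lambda=1$, and it is \emph{short} if $\ell_k(\gamma)\le k(x,y)+1$. A domain with $(\Omega,k)$ geodesic is \emph{quasihyperbolic $a$-John} if all its geodesics are double $a$-cone curves. A homeomorphism between two domains is \emph{$M$-QH} if it is $M$-bi-Lipschitz in their quasihyperbolic metrics.
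\end{defn}

\begin{defn}
Let $(x|y)_w=\frac12(k(x,w)+k(y,w)-k(x,y))$. We call $\Omega$ \emph{$\delta$-hyperbolic}, $\delta\ge1$, if
\[
(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-\delta\qquad\text{for all }x,y,z,w\in\Omega.
\]
\end{defn}

When $(\Omega,k)$ is geodesic, this is equivalent to the thin triangles condition, up to an absolute factor in $\delta$.

\begin{defn}
Suppose that $(\Omega,k)$ is geodesic. Let $\gamma$ range over all geodesics and $\alpha$ over all curves in $\Omega$ with the same end points as $\gamma$. The \emph{$b$-Gehring--Hayman inequality} is the requirement $\ell(\gamma)\le b\,\ell(\alpha)$. The \emph{$b$-ball separation condition} is the requirement $\sigma(z,\alpha)<b\,d_\Omega(z)$ for all $z\in\gamma$.
\end{defn}

\begin{defn}
A domain $\Omega$ is \emph{$a$-LLC-1} if points of $\Omega\cap B(x,r)$ can always be joined in $\Omega\cap B(x,ar)$. It is \emph{$a$-LLC-2} if points of $\Omega\setminus\overline B(x,r)$ can always be joined in $\Omega\setminus\overline B(x,r/a)$. It is \emph{$a$-LLC} if both conditions hold.
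\end{defn}

Gehring and Hayman \cite{GH} proved their inequality for hyperbolic geodesics in simply connected plane domains. Heinonen and Rohde \cite{HR} extended it to quasiconformal images of uniform domains in $\R^n$, and Bonk, Heinonen and Koskela \cite{BHK} to Gromov hyperbolic domains. Further work of Balogh--Buckley \cite{BB}, Koskela--Lammi--Manojlovi\'c \cite{KLM} and Guo--Huang--Wang led to the following statement.

\begin{Thm}[\cite{GHW3}]\label{A}
Let $X$ be a $Q$-doubling length space and let $(\Omega,k)$ be geodesic. Then $\Omega$ is Gromov hyperbolic if and only if it satisfies the ball separation condition. In that case it satisfies the Gehring--Hayman inequality. The constants depend only on each other and on $Q$.
\end{Thm}

Here \emph{$Q$-doubling}, $Q\ge2$, means that no ball of radius $r$ contains more than $Q$ points with mutual distances at least $r/2$. In particular, $\R^n$ is $5^n$-doubling. Gao, Guo, Huang and Wang then characterized uniformity in the same setting.

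\begin{Thm}[\cite{GGHW}]\label{B}
Under the assumptions of Theorem \ref{A}, the following are equivalent, with constants depending on each other and on $Q$:
\begin{enumerate}
\item $\Omega$ is uniform;
\item $\Omega$ is LLC and satisfies the ball separation condition;
\item $\Omega$ is LLC-1 and quasihyperbolic John.
\end{enumerate}
\end{Thm}

The proofs of all these results use volume or packing estimates, although the notions involved make no reference to dimension. It is a long-standing problem whether this is only a feature of the methods.

\begin{Ques}\label{Q}
\begin{enumerate}
\item Let a domain in a Banach space be freely quasiconformally, or coarsely quasihyperbolically, equivalent to a uniform domain. Do its quasigeodesics satisfy the Gehring--Hayman inequality?
\item Is every Gromov hyperbolic John domain in a Banach space inner uniform?
\end{enumerate}
\end{Ques}

The first question goes back to Heinonen--Rohde \cite[Remark 2.25]{HR} and V\"ais\"al\"a \cite[Section 6]{V05b}. The second is an instance of the problem, raised in \cite[p.~5]{BHK}, of relating uniformity and hyperbolicity in infinite dimensions. We follow the account of this history in \cite[Section 1]{GHW1}. An $M$-QH map is both freely quasiconformal and coarsely quasihyperbolic \cite{V90,V91}. Our main result therefore answers both questions negatively, in every infinite-dimensional Banach space and already for images of the ball.

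\begin{thm}\label{main}
There is an absolute constant $M$ such that every infinite-dimensional real Banach space $E$ contains two $M$-QH images $\Omega$, $\Omega'$ of its unit ball with the following properties.
\begin{enumerate}
\item Both domains are Gromov hyperbolic. The domain $\Omega$ is bounded, $M$-LLC and $M$-John, and each of its $\lambda$-quasigeodesics is a double $a(\lambda)$-cone curve.
\item There are $p_i,q_i\in\Omega$ with $\sigma(p_i,q_i)\to0$ such that, for each $\lambda$ and all large $i$, every $\lambda$-quasigeodesic from $p_i$ to $q_i$ has diameter at least $c(\lambda)>0$. Moreover, $\Omega$ is not inner uniform.
\item For all $\lambda,b\ge1$ there is a curve $\alpha\subset\Omega'$ such that every $\lambda$-quasigeodesic with the same end points contains a point $z$ with $\dist(z,\alpha)>b\,d_{\Omega'}(z)$.
\end{enumerate}
\end{thm}

The construction has a quantitative Euclidean version.

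\begin{thm}\label{lower}
There are absolute constants $M,\delta_0,n_0$ and $c>0$ with the following property. For $n\ge n_0$ there are $\delta_0$-hyperbolic domains $\Omega_n,\Omega_n'\subset\R^n$, both $M$-QH images of the unit ball, such that:
\begin{enumerate}
\item $\Omega_n$ is $M$-LLC and quasihyperbolic $M$-John, and it satisfies the $M$-ball separation condition;
\item $\Omega_n$ fails the $e^{cn}$-Gehring--Hayman inequality and is not $e^{cn}$-inner uniform;
\item $\Omega_n'$ fails the $e^{cn}$-ball separation condition.
\end{enumerate}
\end{thm}

A positive answer to Question \ref{Q}(1), with a constant independent of the dimension, was announced in the preprint \cite{GHW1}. A positive answer to Question \ref{Q}(2) is quoted in \cite{GGHW} from \cite[Theorem 1.6]{GHLW}. Theorems \ref{main} and \ref{lower} show that these two statements are false. We have not attempted to locate the step at which their proofs fail. There is no conflict with Theorems \ref{A} and \ref{B}; rather, we see that their constants must depend on $Q$. Note also that we keep the QH constant fixed as $n\to\infty$, and not the classical maximal dilatation.

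Our next theorem shows that the failure is never worse than exponential.

\begin{thm}\label{upper}
Let $X$ be a $Q$-doubling length space and let $\Omega\subsetneq X$ be a $\delta$-hyperbolic domain with $(\Omega,k)$ geodesic. Then $\Omega$ satisfies the Gehring--Hayman inequality and the ball separation condition with constant $Q^{2000\delta}$.
\end{thm}

Compared with Theorem \ref{A}, the new point is the power dependence on $Q$, which matches Theorem \ref{lower}.

\begin{cor}
Let $b(n,\delta)$ be the optimal Gehring--Hayman constant, or the optimal ball separation constant, for the class of $\delta$-hyperbolic domains in $\R^n$. Then
\[
e^{cn}\le b(n,\delta)\le 5^{2000\,\delta n}\qquad\text{for }n\ge n_0,\ \delta\ge\delta_0.
\]
\end{cor}

Finally, we return to the problem behind \cite{GGHW}, that of describing quasihyperbolic John domains. In doubling spaces they are the inner uniform domains \cite{GHW3,GGHW}. By Theorem \ref{lower}, this description is not dimension-free. The following one is, provided that geodesics are replaced by short curves.

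\begin{thm}\label{john}
\begin{enumerate}
\item Let $\Omega$ be a proper subdomain of any length space. All short curves in $\Omega$ are double cone curves with a common constant if and only if $\Omega$ is John and Gromov hyperbolic. The constants depend only on each other.
\item There is a locally compact, quasihyperbolic $1$-John domain in a length space, with $\sigma=d$, which is not Gromov hyperbolic.
\end{enumerate}
\end{thm}

The ``if'' part of (1) is essentially due to Zhou and Ponnusamy \cite[Theorem 1.3]{ZP}; see also \cite{AP}. They asked whether quasihyperbolic John length spaces are Gromov hyperbolic, and this was confirmed in \cite{GHW3} under the doubling assumption. Part (2) shows that the answer is negative in general.

Let us describe the idea behind Theorem \ref{main}. V\"ais\"al\"a's broken tube \cite{V04} folds a neighborhood of a line into a bounded part of Hilbert space. We fold a neighborhood of the hyperbolic plane $\{(s,t):t>0\}$ instead, and then shrink the slice at height $t$ to size $t^2$. A horocyclic arc of hyperbolic length $1/t$ acquires length about $t$, while the geodesic between its end points must still climb to height about $1$. In $\R^n$ there are exponentially many almost orthogonal directions, so the folding can be continued down to $t=e^{-cn}$.

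The proof of Theorem \ref{upper} is a discrete form of the modulus and Frostman measure argument of \cite[Section 4]{KLM}. It is arranged so that neither a measure nor a uniformization is needed, and so that only one power of $Q$ is lost.

\medskip
\textbf{Structure.} Section \ref{sec2} collects elementary estimates and the known results that we use. The theorems are proved in Section \ref{sec3}. The appendix contains the proofs of the elementary lemmas.

\smallskip
\textbf{Notations.} The letters $C,c$ denote positive absolute constants which may change from line to line. Any other dependence is indicated. We write $A\asymp B$ if $cB\le A\le CB$. Norms are denoted by $|\cdot|$, and $B(x,r)$ is an open ball of the ambient space.

\section{Some elementary estimates}\label{sec2}

Since $d_\Omega$ is $1$-Lipschitz, integration along a curve $\gamma\subset\Omega$ from $x$ to $y$ gives
\begin{equation}\label{basic}
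(1-e^{-k(x,y)})\,d_\Omega(x)\le\ell(\gamma)\le(e^{\ell_k(\gamma)}-1)\,d_\Omega(x),
\qquad
\Big|\log\frac{d_\Omega(y)}{d_\Omega(x)}\Big|\le k(x,y).
\end{equation}
In a length space $B(x,d_\Omega(x))\subset\Omega$, and \eqref{basic} applied to nearly shortest curves yields
\begin{equation}\label{whitney}
k(x,y)\le\log2\qquad\text{if }d(x,y)\le\tfrac12d_\Omega(x).
\end{equation}

The next three lemmas are standard and are proved in the appendix.

\begin{lem}\label{cone}
Let $\beta$ be a curve from $u$ to $v$ such that $\ell(\beta[u,w])\le a\,d_\Omega(w)$ for all $w\in\beta$, where $a\ge1$. Then
\[
\ell_k(\beta)\le3a\log\Big(1+\frac{\ell(\beta)}{d_\Omega(u)}\Big)\le3a\log\frac{3a\,d_\Omega(v)}{d_\Omega(u)}.
\]
\end{lem}

\begin{lem}\label{packing}
Let $X$ be $Q$-doubling, $\nu=\log_2Q$ and $0<r\le R$. An $r$-separated subset of a ball of radius $R$ has at most $(4R/r)^\nu$ points.
\end{lem}

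\begin{lem}[cf.~\cite{J}]\label{lift}
Let $E$ be a Banach space and let $G:B(x,r)\to E$ be a $C^1$ map. Suppose that $DG$ is everywhere invertible, with $\|DG^{-1}\|\le1/m$. Then $G(B(x,r))\supset B(G(x),mr)$.
\end{lem}

We also need the following results from the literature.

\begin{lem}\label{banach}
For proper subdomains of Banach spaces the following hold.
\begin{enumerate}
\item Any two points are joined by a $2$-quasigeodesic \cite[Theorem 3.3]{V91}.
\item Balls are $C$-uniform. In an $a$-uniform domain, each $\lambda$-quasigeodesic is a double $C(a,\lambda)$-cone curve \cite[Section 6]{V91}.
\item An $M$-QH image of an $a$-uniform domain is $C(a,M)$-hyperbolic; see \cite[Section 2]{V05b} and \cite[Section 3]{V05a}.
\end{enumerate}
\end{lem}

\begin{lem}[{\cite[Sections 2, 3 and 5]{V05a}}]\label{hyp}
Let $\Omega$ be $\delta$-hyperbolic.
\begin{enumerate}
\item If $\eps=1/(5\delta)$, then for all $z,w_0,\dots,w_m\in\Omega$ with $m\ge1$,
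\[
\sum_{i=1}^m e^{-\eps(w_{i-1}|w_i)_z}\ge\tfrac12e^{-\eps(w_0|w_m)_z}.
\]
\item Let $\beta$ be a curve from $x$ to $y$ with $\ell_k(\beta[u,v])\le\lambda k(u,v)+\mu$ for all its subcurves. There is $R=R(\delta,\lambda,\mu)$ such that $(x|y)_w\le R$ for $w\in\beta$, and $k(u,\beta)\le(x|y)_u+R$ for $u\in\Omega$.
\end{enumerate}
\end{lem}

Part (1) is the estimate underlying the construction of visual metrics. Part (2) is the stability theorem for quasigeodesics, combined with the standard estimate for the distance to a short curve.

\section{Proofs of the main results}\label{sec3}

We prove Theorems \ref{main} and \ref{lower} together. In Subsections \ref{technical} and \ref{examples}, $E$ is either an infinite-dimensional Banach space or $\R^n$ with $n$ large.

Take an Auerbach basis of a two-dimensional subspace and extend its coordinate functionals by the Hahn--Banach theorem. This gives a splitting $E=\R\times\R\times E_0$ for which the norm of $E$ is within a factor $3$ of
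\[
|(s,t,y)|=\max\{|s|,|t|,|y|\}.
\]
For $E=\R^n$ we take $E_0=\R^{n-2}$. We work with this maximum norm. Returning to the original norm changes lengths, quasihyperbolic lengths and quasigeodesic constants only by absolute factors.

\subsection{A technical lemma}\label{technical}

Put $\kappa=0$ if $\dim E=\infty$, and $\kappa=e^{-n/50000}$ if $E=\R^n$. We assume $\kappa\le1/4$. Let
\[
U=\{(s,t,y)\in E:\ |s|<1,\ \kappa<t<1,\ |y|<t\}.
\]
We call $t$ the \emph{height} of $(s,t,y)$. The set $U$ is convex, has diameter at most $2$, and contains the ball of radius $1/4$ about $(0,\frac12,0)$. Its Minkowski functional about this point therefore defines a radial $C$-bi-Lipschitz self-map of $E$ taking the unit ball onto $U$. In particular, $U$ is $C$-uniform and is a $C$-QH image of the unit ball.

We also use the larger sets
\[
P=\{(s,t):\ |s|\le2,\ \kappa/2\le t\le2,\ t>0\},\qquad
U^*=\{(s,t,y):\ (s,t)\in P,\ |y|\le3t\}.
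\]
If $x\in U$ has height $t$, then $\overline B(x,t/2)\subset U^*$, and heights in this ball are comparable to $t$. The ball contains a point outside $U$, obtained by lowering $t$ and increasing $|y|$ by $t/2$. Thus $d_U(x)\le t/2$.

\begin{lem}\label{map}
There is a smooth map $G:\{t>0\}\to E$ which is injective on $U^*$ and has the following properties at each $x=(s,t,y)\in U^*$.
\begin{enumerate}
\item The second coordinate of $G(x)$ is $t^2$, and $|G(x)|\le Ct^2$.
\item $DG(x)$ is invertible, and $|DG(x)v|\asymp t|v|$ for all $v\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1: folding the hyperbolic plane.}
Fix a smooth even function $\varphi\ge0$ on $\R$ which vanishes outside $(-2,2)$ and satisfies $\varphi'<0$ on $(0,2)$. For $i=(j,m)\in\mathbb Z^2$ put
\[
\varphi_i(s,t)=\varphi(\log t-j)\,\varphi(e^{-j}s-m).
\]
This family is locally finite on $\{t>0\}$, and at most $16$ of its members are nonzero at any point. Let $I$ be the set of indices for which $\varphi_i$ does not vanish identically on $P$. If $\kappa>0$, these indices satisfy $\log(\kappa/2)-2<j<3$ and $|m|<2e^{-j}+2$, so $\#I\le C/\kappa$.

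There are $v_i\in E_0$ and $v_i^*\in E_0^*$, $i\in I$, such that
\begin{equation}\label{system}
|v_i|=1,\qquad |v_i^*|\le4,\qquad v_i^*(v_i)=1,\qquad |v_i^*(v_{i'})|\le\tfrac1{100}\quad(i\ne i').
\end{equation}
In infinite dimensions, take a normalized basic sequence with basis constant at most $2$ and extend its coordinate functionals. In $\R^{n-2}$, take independent random sign vectors divided by $\sqrt{n-2}$, and put $v_i^*=\langle v_i,\cdot\rangle$. By Hoeffding's inequality, a given pair violates \eqref{system} with probability at most $2e^{-(n-2)/20000}$. There are at most $Ce^{n/25000}$ pairs, so a good choice exists for large $n$.

If at most $32$ of the real numbers $a_i$ are nonzero, then \eqref{system} gives
\begin{equation}\label{sparse}
\Big|\sum a_iv_i\Big|\ge\tfrac18\max|a_i|,\qquad
\Big(\sum a_iv_i^*\Big)\Big(\sum a_iv_i\Big)\ge\tfrac12\sum a_i^2.
\end{equation}
Write $D_1=t\,\partial_s$ and $D_2=t\,\partial_t$, and define
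\[
\Phi=\sum_{i\in I}\varphi_i\,v_i,\qquad\Theta=\sum_{i\in I}(D_1\varphi_i)\,v_i^*.
\]
Since $te^{-j}\asymp1$ on the support of $\varphi_{(j,m)}$, we have
\begin{equation}\label{bounded}
|\Phi|,\ |D_1\Phi|,\ |D_2\Phi|,\ |\Theta|,\ |D_1\Theta|,\ |D_2\Theta|\le C.
\end{equation}

Given $(s,t)\in P$, choose $i=(j,m)$ with $|\log t-j|\le\frac12$ and $e^{-j}s-m\in[\frac14,\frac54]$. The function $\varphi$ is nonincreasing on $[0,\infty)$, and $\varphi'\le-c$ on $[\frac14,\frac32]$. Hence $|D_1\varphi_i(s,t)|\ge c$, and
\[
\varphi_i(s,t)-\varphi_i(s',t)\ge c\min\{(s'-s)/t,1\}\qquad\text{for }s'>s.
\]
By \eqref{sparse}, there is an absolute constant $c_0>0$ such that, on $P$,
\begin{equation}\label{separated}
\Theta(D_1\Phi)\ge c_0,\qquad
|\Phi(s,t)-\Phi(s',t)|\ge c_0\min\Big\{\frac{|s-s'|}t,1\Big\}.
\end{equation}

For a small absolute constant $\eps>0$, fixed in Steps 2 and 3, define
\begin{equation}\label{defG}
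G(s,t,y)=t^2\big(\Theta(s,t)(u),\ 1,\ \Phi(s,t)+u\big),\qquad u=\frac{\eps y}t.
\end{equation}
On $U^*$ we have $|u|\le3\eps$, so (1) holds.

\smallskip
\textbf{Step 2: injectivity.}
Suppose that two points of $U^*$ have the same image. By (1) they have the same height, so they can be written $(s,t,y)$ and $(s',t,y')$. Then
\[
\Phi(s,t)+u=\Phi(s',t)+u'=:z.
\]
If $6\eps<c_0$, then \eqref{separated} gives $|s-s'|\le6\eps t/c_0$. Hence $|z-\Phi(r,t)|\le C\eps$ for all $r$ between $s$ and $s'$. The function
\[
g(r)=\Theta(r,t)\big(z-\Phi(r,t)\big)
\]
satisfies $g(s)=g(s')$, because the first coordinates in \eqref{defG} agree. On the other hand, between $s$ and $s'$,
\[
t\,g'(r)=(D_1\Theta)(z-\Phi)-\Theta(D_1\Phi)\le C\eps-c_0<0
\]
if $\eps$ is small. Therefore $s=s'$, and then $y=y'$.

\smallskip
\textbf{Step 3: the derivative.}
For $v=(\dot s,\dot t,\dot y)\in E$ put
\[
\xi=\frac{\dot s}t,\qquad\eta=\frac{\dot t}t,\qquad w=\frac{\eps(\dot y-\eta y)}t.
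\]
Thus $w$ is the derivative of $u$ in the direction $v$. Since $|y|\le3t$, the linear map $v/t\mapsto(\xi,\eta,w)$ and its inverse have norms at most $C/\eps$. Differentiating \eqref{defG}, we get
\[
t^{-2}DG(x)v=\eta\big(2\Theta(u)+(D_2\Theta)(u),\ 2,\ 2\Phi+2u+D_2\Phi\big)+(p,0,q),
\]
where
\[
p=\xi\,(D_1\Theta)(u)+\Theta(w),\qquad q=\xi\,D_1\Phi+w.
\]
By \eqref{bounded}, the right-hand side is a linear function of $(\xi,\eta,w)$ of norm at most $C$. Its second coordinate determines $\eta$, and the other two then determine $p$ and $q$. For arbitrary $p,q$, the last system has the unique solution
\[
\xi=\frac{\Theta(q)-p}{\Theta(D_1\Phi)-(D_1\Theta)(u)},\qquad w=q-\xi\,D_1\Phi,
\]
since the denominator is at least $c_0-C\eps\ge c_0/2$ for small $\eps$. So this linear function is invertible, with inverse of norm at most $C$. Fixing $\eps$, we obtain (2).
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{lower}}\label{examples}

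Let $\Omega=G(U)$. By Lemma \ref{map} and the inverse function theorem, $\Omega$ is a bounded domain, $0\notin\Omega$, and $G:U\to\Omega$ is a diffeomorphism.

\smallskip
\textbf{Step 1: $G$ is $C$-QH.}
Let $x\in U$ have height $t$. Lemmas \ref{lift} and \ref{map} give an absolute constant $c_1>0$ with
\begin{equation}\label{open}
G(B(x,r))\supset B(G(x),c_1tr)\qquad\text{for }0<r\le t/2.
\end{equation}
Taking $r=d_U(x)$, we get $d_\Omega(G(x))\ge c_1t\,d_U(x)$. Conversely, choose $b\notin U$ with $|x-b|\le\min\{2d_U(x),t/2\}$. Then $b\in U^*$, so $G(b)\notin\Omega$ by injectivity. Also $|G(b)-G(x)|\le Ct\,d_U(x)$. Thus
\begin{equation}\label{distance}
d_\Omega(G(x))\asymp t\,d_U(x).
\end{equation}
Together with Lemma \ref{map}(2), this shows that $G$ changes quasihyperbolic lengths by at most an absolute factor. So $\Omega$ is a $C$-QH image of the unit ball. It is $C$-hyperbolic by Lemma \ref{banach}(3).

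\smallskip
\textbf{Step 2: quasigeodesics are cone curves.}
Let $\gamma$ be a $\lambda$-quasigeodesic in $\Omega$. Then $\beta=G^{-1}\gamma$ is a $C\lambda$-quasigeodesic in $U$. By Lemma \ref{banach}(2), it is a double $A$-cone curve with $A=A(\lambda)$.

Let $z\in\beta$ have height $t$. One of the two parts into which $z$ divides $\beta$, say $\beta_1$, has length at most $A\,d_U(z)\le At$. Heights on $\beta_1$ are therefore at most $2At$, and \eqref{distance} gives
\[
\ell(G\beta_1)\le CA^2t\,d_U(z)\le CA^2d_\Omega(G(z)).
\]
Thus $\gamma$ is a double $CA^2$-cone curve. By Lemma \ref{banach}(1), $\Omega$ is $a$-John for an absolute constant $a$. If $E=\R^n$, it also follows that $\Omega$ is quasihyperbolic $C$-John. This implies the $C$-ball separation condition, since each point $z$ of a geodesic is within inner distance $Cd_\Omega(z)$ of one of its end points.

\smallskip
\textbf{Step 3: $\Omega$ is $C$-LLC.}
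Let $p=G(x)$ and $p'=G(x')$, where $x,x'\in U$ have heights $t\ge t'$. Let $\alpha$ be the image of the segment $[x,x']$. Heights on this segment are at most $t$.

If $|p-p'|\ge c_1t^2/2$, then $\diam\alpha\le Ct^2\le C|p-p'|$ by Lemma \ref{map}(1). Otherwise, \eqref{open} and injectivity on $U^*$ give $|x-x'|\le|p-p'|/(c_1t)$, whence $\ell(\alpha)\le C|p-p'|$. In both cases $\diam\alpha\le C|p-p'|$, which implies LLC-1.

For LLC-2, join two points of $\Omega\setminus\overline B(w,r)$ by a double $a$-cone curve, and put $B_0=\overline B(w,r/(5a))$. If the curve meets $B_0$ at a point $z$, then $d_\Omega(z)\ge4r/(5a)$, so $B_0\subset\Omega$. In that case, replace the part of the curve between its first and last points in $B_0$ by a curve on the sphere $\partial B_0$. In either case we obtain a curve in $\Omega\setminus\overline B(w,r/(10a))$.

\smallskip
\textbf{Step 4: failure of the Gehring--Hayman inequality.}
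For small $h>0$ with $h\ge2\kappa$, let
\[
p_h=G(-\tfrac12,h,0),\qquad q_h=G(\tfrac12,h,0),\qquad
\alpha_h=G\big([-\tfrac12,\tfrac12]\times\{h\}\times\{0\}\big).
\]
By Lemma \ref{map} and \eqref{distance},
\begin{equation}\label{shortcut}
\sigma(p_h,q_h)\le\ell(\alpha_h)\le Ch,\qquad\alpha_h\subset B(0,Ch^2),\qquad
d_\Omega(p_h)\asymp d_\Omega(q_h)\asymp h^2.
\end{equation}
Let $\gamma$ be a $\lambda$-quasigeodesic from $p_h$ to $q_h$. As in Step 2, $G^{-1}\gamma$ is a double $A$-cone curve, and its length is at least $1$. At its midpoint $d_U\ge1/(2A)$, so the height there is at least $1/A$. Hence
\begin{equation}\label{high}
\gamma\text{ contains a point whose second coordinate is at least }A(\lambda)^{-2}.
\end{equation}
It follows that $\diam\gamma\ge A(\lambda)^{-2}-h^2$, although $\sigma(p_h,q_h)\le Ch$.

\smallskip
\textbf{Step 5: failure of inner uniformity.}
Suppose that $\Omega$ is $h^{-1/4}$-inner uniform. Then $p_h$ and $q_h$ are joined by a double $h^{-1/4}$-cone curve $\beta$ with $\ell(\beta)\le Ch^{3/4}$. Applying Lemma \ref{cone} to its two halves and using \eqref{shortcut}, we get
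\[
\ell_k(\beta)\le Ch^{-1/4}\log(1/h).
\]
On the other hand, the second coordinate is at most $Ch^{3/4}$ along $\beta$. So heights on $G^{-1}\beta$ are at most $Ch^{3/8}$. This curve has length at least $1$, and Step 1 gives $\ell_k(\beta)\ge ch^{-3/8}$. The two estimates are incompatible when $h$ is less than an absolute constant.

\smallskip
\textbf{Step 6: the domain $\Omega'$.}
Let $\iota(x)=x/|x|^2$ and $\Omega'=\iota(\Omega)$. The map $\iota$ is an involution of $E\setminus\{0\}$, and the triangle inequality gives
\[
|\iota(x)-\iota(y)|\le\frac{3|x-y|}{|x|\,|y|}.
\]
We claim that $d_{\Omega'}(\iota(x))\le6d_\Omega(x)/|x|^2$. If $d_\Omega(x)<|x|/2$, apply the last inequality to nearly closest points $y\notin\Omega$. Otherwise use $0\notin\Omega'$. The same estimate holds with $\Omega$ and $\Omega'$ interchanged. Hence $\iota:\Omega\to\Omega'$ is $18$-QH, and $\Omega'$ is a $C$-hyperbolic, $C$-QH image of the unit ball.

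A $\lambda$-quasigeodesic in $\Omega'$ from $\iota(p_h)$ to $\iota(q_h)$ is the image of a $C\lambda$-quasigeodesic in $\Omega$. By \eqref{high}, it contains a point $z$ with $d_{\Omega'}(z)\le|z|\le C(\lambda)$. By \eqref{shortcut}, the curve $\iota(\alpha_h)$ lies outside $B(0,ch^{-2})$. Thus, for $h$ small in terms of $\lambda$,
\[
\dist(z,\iota(\alpha_h))\ge c(\lambda)\,h^{-2}d_{\Omega'}(z).
\]

If $\dim E=\infty$, then $\kappa=0$, and letting $h\to0$ in Steps 4--6 proves Theorem \ref{main}. If $E=\R^n$, the geodesics for the Euclidean norm are $C$-quasigeodesics for the maximum norm. Taking $h=2\kappa=2e^{-n/50000}$ then proves Theorem \ref{lower}. \qed

\subsection{Proof of Theorem \ref{upper}}

Let $\Omega$ be as in Theorem \ref{upper}, and put $\nu=\log_2Q\ge1$. Both conclusions follow from one lemma.

\begin{lem}\label{key}
Let $z\in\Omega$, and let $\alpha\subset\Omega$ be a curve whose end points $x,y$ satisfy $(x|y)_z\le3\delta$. Let $o\in\Omega$ and $r\ge d_\Omega(o)$, and put $F(w)=\log(r+\sigma(o,w))$. Then
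\[
\Lambda:=\min_{w\in\alpha}|F(w)-F(z)|\le1320\,\nu\delta.
\]
\end{lem}

\begin{proof}
Put $\theta(w)=d_\Omega(w)e^{-F(w)}$. Then $\theta\le1$, because $r\ge d_\Omega(o)$. By \eqref{basic}, $\sigma(w,w')\le(e^{k(w,w')}-1)d_\Omega(w)$. It follows first that $F$ is $1$-Lipschitz with respect to $k$, and then that
\begin{equation}\label{increment}
|F(w)-F(w')|\le e(e-1)\theta(w)\le5\theta(w)\qquad\text{if }k(w,w')\le1.
\end{equation}
We may assume that $\Lambda\ge20\delta$. In particular, $k(z,x)\ge20\delta$.

\smallskip
\textbf{Step 1: a spread-out family of geodesics.}
Let $\eps=1/(5\delta)$. Define $\psi(w)$ as the infimum of the sums in Lemma \ref{hyp}(1) over all chains from $x$ to $w$ with at least one step. Moving the last point of a chain shows that $\psi(w')\le e^{\eps k(w,w')}\psi(w)$, so $\psi$ is continuous. Adding a point to a chain shows that
\begin{equation}\label{visual}
|\psi(w)-\psi(w')|\le e^{-\eps(w|w')_z}.
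\end{equation}
Moreover, $\psi(y)-\psi(x)\ge\frac12e^{-3/5}-e^{-4}>\frac14$.

Fix an integer $N\ge\exp(\eps\max_{w\in\alpha}k(z,w))$. Choose $w_1,\dots,w_N\in\alpha$ with
\[
\psi(w_p)=\psi(x)+\frac p{4N}.
\]
Fix a geodesic from $z$ to each $w_p$. For integers $0\le j\le k(z,w_p)$, let $z_{p,j}$ be its point at distance $j$ from $z$. Let $\mathcal P$ be the set of pairs $(p,j)$ with $|F(z_{p,j})-F(z)|<\Lambda$, and let
\[
\mathcal P_i=\{(p,j)\in\mathcal P:\ i\le\eps j<i+1\},\qquad
S_i=\frac1N\sum_{(p,j)\in\mathcal P_i}\theta(z_{p,j}).
\]
For each $p$, sum \eqref{increment} along $z_{p,0},z_{p,1},\dots,w_p$ until $|F-F(z)|$ first reaches $\Lambda$. Averaging over $p$ gives
\begin{equation}\label{average}
\Lambda\le5\sum_{i\ge0}S_i.
\end{equation}
Each $p$ occurs in at most $6\delta$ pairs of $\mathcal P_i$. In particular, $S_i\le6\delta$.

\smallskip
\textbf{Step 2: two counting estimates.}
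First, a set $V$ of $k$-diameter at most $2$ contains $z_{p,j}$ for at most $18Ne^{-i}$ pairs $(p,j)\in\mathcal P_i$. Indeed, if $(p,j)$ and $(q,j')$ are two such pairs, the triangle inequality gives
\[
(w_p|w_q)_z\ge\tfrac12(j+j')-1\ge i/\eps-1.
\]
By \eqref{visual}, $|p-q|\le5Ne^{-i}$. If $\mathcal P_i\ne\emptyset$, then $Ne^{-i}\ge1$ by the choice of $N$. So at most $6Ne^{-i}$ values of $p$ occur, each with at most three values of $j$.

Second, for $0<\tau\le1$, the set
\[
\{w\in\Omega:\ |F(w)-F(z)|<\Lambda,\ \theta(w)>\tau\}
\]
is covered by at most $3\Lambda(22/\tau)^\nu$ sets of $k$-diameter at most $2$. To see this, split it into at most $3\Lambda$ classes, on each of which $R/e\le e^F<R$ for some $R$. Such a class lies in $B(o,R)$, and $d_\Omega>\tau R/e$ on it. By Lemma \ref{packing}, a maximal $\tau R/(2e)$-separated subset of the class has at most $(22/\tau)^\nu$ points. By \eqref{whitney}, the $k$-balls of radius $1$ about these points cover the class.

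\smallskip
\textbf{Step 3: summation.}
Let $i_0=\lceil20\nu\rceil\le21\nu$. For $i\ge i_0$ put $\tau_i=22e^{-i/(2\nu)}\le1$. In $S_i$, separate the terms with $\theta\le\tau_i$ from the others. By Step 2,
\[
S_i\le6\delta\tau_i+3\Lambda e^{i/2}\cdot18e^{-i}=6\delta\tau_i+54\Lambda e^{-i/2}.
\]
We have $\sum_{i\ge i_0}\tau_i\le\nu$ and $270\sum_{i\ge20}e^{-i/2}<\frac12$. Hence \eqref{average} gives
\[
\Lambda\le5(6\delta\cdot21\nu+6\delta\nu)+\tfrac12\Lambda,
\]
that is, $\Lambda\le1320\nu\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Put $H=e^{1320\nu\delta}$, and note that $3e^{4\delta}H\le Q^{2000\delta}$. Let $\gamma:[0,L]\to\Omega$ be a geodesic from $x$ to $y$, parametrized by quasihyperbolic length. Let $\alpha\subset\Omega$ be any curve from $x$ to $y$.

If $z\in\gamma$, then $(x|y)_z=0$. Lemma \ref{key} with $o=z$ and $r=d_\Omega(z)$ gives $\sigma(z,\alpha)<Hd_\Omega(z)$. This is the ball separation condition.

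We turn to the Gehring--Hayman inequality, and may assume that $\alpha$ is rectifiable. If $L\le4\delta$, then \eqref{basic} gives $\ell(\gamma)\le e^{4\delta}\ell(\alpha)$. Otherwise choose $0=t_0<\dots<t_m=L$ with $2\delta\le t_i-t_{i-1}\le4\delta$. The function $w\mapsto(w|y)_x$ is $1$-Lipschitz with respect to $k$, and it takes the values $0$ at $x$ and $L$ at $y$. Let $u_i$ be the first point of $\alpha$ at which it equals $t_i$. The subcurves $\alpha_i=\alpha[u_{i-1},u_i]$ are consecutive.

Fix $i$, and write $t=t_{i-1}$, $z=\gamma(t)$, $u=u_{i-1}$ and $v=u_i$. Since $(y|z)_x=t$, hyperbolicity gives
\[
(u|z)_x\ge t-\delta,\qquad(v|z)_x\ge t-\delta.
\]
It also gives $t=(u|y)_x\ge\min\{(u|v)_x,t+2\delta\}-\delta$, whence $(u|v)_x\le t+\delta$. Therefore
\[
(u|v)_z=k(x,z)+(u|v)_x-(u|z)_x-(v|z)_x\le3\delta.
\]
Since $k(u,v)\ge2\delta$, \eqref{basic} shows that $2\ell(\alpha_i)\ge d_\Omega(u)$. Apply Lemma \ref{key} to $\alpha_i$, with $o=u$ and $r=2\ell(\alpha_i)$. On $\alpha_i$ we have $e^F\le3\ell(\alpha_i)$, so
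\[
d_\Omega(z)\le e^{F(z)}\le3H\ell(\alpha_i).
\]
By \eqref{basic}, $\ell(\gamma|_{[t_{i-1},t_i]})\le3e^{4\delta}H\ell(\alpha_i)$. Summing over $i$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{john}}

\begin{proof}[Proof of (1)]
Suppose that all short curves are double $a$-cone curves. Any two points are joined by a short curve, so $\Omega$ is $a$-John.

We prove hyperbolicity by Dehn's shortening argument. Let $Y$ be the graph with vertex set $\Omega$ in which distinct $x,y$ are joined by an edge of length $1$ when $k(x,y)<1$. Since $k$ is a length metric, $k\le d_Y\le k+1$ on $\Omega$. Fix an integer $T>ea+1$.

Consider a closed edge path with at least $2T$ edges, and let $z$ be a vertex of it at which $d_\Omega$ is smallest. We claim that the subpath with $T$ edges on each side of $z$ is not a geodesic of $Y$. Suppose it is. Replacing each edge by a curve of quasihyperbolic length less than $1$, we obtain a short curve through $z$ on which $d_\Omega\ge d_\Omega(z)/e$. Both parts into which $z$ divides it have quasihyperbolic length at least $T-1$. So both have length at least $(T-1)d_\Omega(z)/e>a\,d_\Omega(z)$, contrary to the hypothesis.

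Thus the closed path can be shortened by cutting off a loop with fewer than $4T$ edges. By induction, every closed edge path of length $L$ is filled by at most $L$ loops of length less than $4T$. A geodesic space with such a linear isoperimetric inequality is Gromov hyperbolic, quantitatively \cite[Theorem III.H.2.9]{BH}. Hence $Y$, and with it $\Omega$, is $C(a)$-hyperbolic.

For the converse we follow \cite{ZP}. Let $\Omega$ be $a$-John and $\delta$-hyperbolic. In the rest of this proof, constants may depend on $a$ and $\delta$. Let $\gamma$ be a short curve from $x$ to $y$, and let $z\in\gamma$. Let $\beta$ be a double $a$-cone curve from $x$ to $y$, with midpoint $o$. By Lemma \ref{cone} and \eqref{basic}, Lemma \ref{hyp}(2) applies to all subcurves of either half of $\beta$.

Since $(y|o)_x+(x|o)_y=k(x,y)$, we may assume by symmetry that $k(x,z)\le(y|o)_x+1$. For $u\in\gamma[x,z]$ we have $k(x,u)\le k(x,z)+1$ and $(u|y)_x\ge k(x,u)-1$. Hence
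\[
(x|o)_u=k(x,u)-(u|o)_x\le\delta+2.
\]
So there are $u',z'\in\beta[x,o]$ with $k(u,u')\le C$ and $k(z,z')\le C$.

If $u'$ precedes $z'$, Lemma \ref{cone} gives $d_\Omega(u')\le3a\,e^{-k(u',z')/(3a)}d_\Omega(z')$. Otherwise $(x|u')_{z'}\le C$, and so $k(u',z')\le C+k(x,u')-k(x,z')\le C$. In both cases,
\[
d_\Omega(u)\le Ce^{-k(u,z)/(3a)}d_\Omega(z)\le Ce^{-\ell_k(\gamma[u,z])/(3a)}d_\Omega(z).
\]
Integrating with respect to quasihyperbolic length yields $\ell(\gamma[x,z])\le Cd_\Omega(z)$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $\Omega=\R^2$, with coordinates $(p,q)$, and let $\omega(q)=1+(1+e^q)^{-1}$. Thus $\omega$ is strictly decreasing and $1<\omega<2$. Let $d$ be the length metric with element
\[
e^q\max\{\omega(q)|dp|,|dq|\},
\]
and let $X$ be the completion of $(\Omega,d)$. Then $X$ is a length space, and $\Omega$ is a locally compact domain in $X$ with $\sigma=d$.

The downward vertical ray from $(p,q)$ has length $e^q$ and has no limit in $\Omega$. For each $r<e^q$, the curves of length at most $r$ from $(p,q)$ stay in a compact subset of $\Omega$. Hence $d_\Omega(p,q)=e^q$, and $k$ has length element $\max\{\omega(q)|dp|,|dq|\}$. So $(\Omega,k)$ is a proper geodesic space which is bi-Lipschitz equivalent to the Euclidean plane. In particular, it is not Gromov hyperbolic.

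Let $(p(t),q(t))$, $0\le t\le L$, be a unit speed geodesic from $(p_0,q_0)$ to $(p_1,q_1)$. Then
\[
q(t)\le g_L(t):=\min\{q_0+t,\ q_1+L-t\}.
\]
Suppose that the inequality is strict somewhere. Then $L>|q_1-q_0|$, and
\[
|p_1-p_0|\le\int_0^L\frac{dt}{\omega(q(t))}<\int_0^L\frac{dt}{\omega(g_L(t))}.
\]
By continuity, there is $L'\in(|q_1-q_0|,L)$ with $|p_1-p_0|<\int_0^{L'}dt/\omega(g_{L'}(t))$. The end points can then be joined by a curve with second coordinate $g_{L'}$ and quasihyperbolic length $L'$. This is impossible, so $q=g_L$.

On the ascending part of the geodesic, the $d$-length up to time $t$ is
\[
\int_0^te^{q_0+\tau}\,d\tau\le e^{q(t)}=d_\Omega(p(t),q(t)).
\]
The descending part is symmetric. Thus $\Omega$ is quasihyperbolic $1$-John.
\end{proof}

\appendix
\section{Proofs of auxiliary results}

\begin{proof}[Proof of Lemma \ref{cone}]
For $w\in\beta$ we have $d_\Omega(u)\le d_\Omega(w)+\ell(\beta[u,w])\le2a\,d_\Omega(w)$. Hence
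\[
d_\Omega(u)+\ell(\beta[u,w])\le3a\,d_\Omega(w).
\]
Integration along $\beta$ gives the first inequality. The choice $w=v$ gives the second.
\end{proof}

\begin{proof}[Proof of Lemma \ref{packing}]
Taking a maximal separated set, we see that each ball is covered by $Q$ balls of half its radius. Put $m=\lceil\log_2(2R/r)\rceil$. A ball of radius $R$ is then covered by $Q^m\le(4R/r)^\nu$ open balls of radius at most $r/2$. Each of these contains at most one point of an $r$-separated set.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lift}]
Let $|v|<mr$. By the inverse function theorem, the path $\tau\mapsto G(x)+\tau v$, $0\le\tau\le1$, has a lift starting at $x$ and defined on a maximal interval. The lift has speed at most $|v|/m<r$, so it stays in $\overline B(x,|v|/m)$. By completeness it has a limit at the end of the interval. The inverse function theorem at this limit shows that the interval is all of $[0,1]$.
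\end{proof}

\end{document}
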